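\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The decay exponent of correlations in the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In thermal equilibrium the Lax matrix of the Toda lattice on $\zz$ is a Jacobi matrix with independent Gaussian and $\chi$ entries. We show that, at every temperature and pressure, the covariance of any two local observables separated by $x$ sites and time $t$ is $O((|x|+|t|)^{-1+\eps})$. The exponent $1$ is the one predicted by generalized hydrodynamics, and it cannot be improved. The proof cuts the Lax matrix at a movable boundary and expands the covariance in the Gamma distributed spectral weights seen from the cut.
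\end{abstract}

\section{Introduction}

This paper is about a tridiagonal random matrix that evolves deterministically. Fix $\theta>0$ and let $L$ be the two-sided Jacobi matrix
\begin{equation}
\label{eq:L}
(Lu)_n=a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1},\qquad b_n\sim\mathcal N(0,1),\quad a_n^2\sim\textup{Gamma}(\theta,1),
\end{equation}
where $a_n>0$ and the variables are independent. We write $\PP$ for its law. Locally this is the Dumitriu--Edelman model \cite{DE} of the $\beta$-Hermite ensemble, with $\beta$ inversely proportional to the size of the matrix. The Toda lattice is the chain with Hamiltonian $\sum_n (p_n^2/2+e^{q_n-q_{n+1}})$. In the variables $a_n=e^{(q_n-q_{n+1})/2}$ and $b_n=p_n$ its equations of motion are
\begin{equation}
\label{eq:toda}
\dot a_n=\tfrac12a_n(b_n-b_{n+1}),\qquad \dot b_n=a_{n-1}^2-a_n^2 .
\end{equation}
They define a flow $L(t)=\Phi_tL$ which preserves $\PP$ and commutes with the shift $S:(a_n,b_n)\mapsto(a_{n+1},b_{n+1})$. The measure $\PP$ is thermal equilibrium at temperature $1$ and pressure $\theta$. The scaling $L(t)\mapsto cL(ct)$ reduces every other temperature to this one.

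Doyon \cite{Doyon} and Spohn \cite{Spohn2} predicted that the correlations of conserved densities decay like $1/t$ along rays, with an explicit profile, and simulations agree \cite{MGK}. For hard rods such formulas go back to Lebowitz, Percus, and Sykes \cite{LPS}. The strongest result we know for the Toda lattice is due to Aggarwal and Nicoletti \cite{AN}, building on \cite{Agg}. For sufficiently small $\theta$ they prove that $t$ times the correlation of two conserved densities converges to the predicted profile as a distribution in $x/t$. Because of the spatial averaging this does not bound the correlation at a given site. We prove a bound with the predicted exponent at every site, for every $\theta$, and for general observables.

By a \emph{local observable} we mean a function of finitely many entries of $L$ which has finite moments of all orders and, for some $C$ and all $K\ge2$, is $K^C$-Lipschitz on the set $\{K^{-1}\le a_n\le K,\ |b_n|\le K\}$. All polynomials in the $a_n$, $\log a_n$ and $b_n$ qualify. In particular so do the stretch, momentum and energy, the higher conserved densities, and their currents.

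\begin{theorem}
\label{thm:main}
Let $\theta>0$ and let $f,g$ be local observables. For every $\eps>0$ there is a constant $C$ such that for all $x\in\zz$ and $t\in\rr$
\[
\big|\Cov\big(g(L),f(S^x\Phi_tL)\big)\big|\le C\,(1+|x|+|t|)^{-1+\eps}.
\]
\end{theorem}

\begin{corollary}
\label{cor:sharp}
The exponent is sharp: $\sup_x|\E[b_0(0)b_x(t)]|=t^{-1+o(1)}$ as $t\to\infty$.
\end{corollary}

\begin{proof}
Let $M=\lceil t^{1+\eps}\rceil$. By \eqref{eq:toda},
\[
\sum_{|x|\le M}\E[b_0(0)b_x(t)]=1+\int_0^t\Cov\big(b_0(0),a_{-M-1}^2(\tau)-a_M^2(\tau)\big)d\tau .
\]
Theorem \ref{thm:main}, applied with a smaller $\eps$, shows that the integral tends to $0$. Hence one of the $2M+1$ terms on the left is at least $c/M$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} gives $\Var\big(\frac1T\int_0^Tf(\Phi_tL)dt\big)\le CT^{-1+\eps}$, so time averages converge to ensemble averages at almost the central limit rate. We do not remove the $\eps$, and we do not prove pointwise convergence to the Doyon--Spohn profile.
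\end{remark}

Our starting point is an idea of Gonzalez and Holcomb \cite{GH}. They move the boundary of the stochastic Airy operator, which amounts to deleting rows of the tridiagonal model. The resulting process is stationary, and the response of the spectrum is given by the spectral weights at the boundary, which are independent Gamma variables. We use the same two properties for $L$. Cut the matrix a little to the left of the origin. The eigenvalues $\lambda$ and weights $w$ at the cut then form a Poisson process \cite{NTT}. Each point may be thought of as a soliton, and $\log(1/w)$ measures its distance from the cut. The observable $g$ depends on few of these points. The observable at $(x,t)$ typically feels a point only through $\lambda$ and through the side on which the soliton passes. Such a point may therefore be averaged over a distance of order $t$, which gains a factor $t^{-1/2}$. This takes care of all terms of order two and higher in the chaos expansion of the covariance. Stationarity reduces the first order term to the chance that a single soliton visits both observables, and we show that this is of order $1/t$ as well.

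Several ingredients come from earlier work. The connection between the Toda lattice and \cite{DE} is due to Spohn \cite{Spohn1}. Locating solitons through the first entries of eigenvectors is central to \cite{Agg}. Inserting an eigenvalue by double commutation is classical \cite{GT,Teschl}. Passing to coordinates in which the particles move freely is how ergodic properties of hard rods were proved \cite{Sinai}. For the KdV equation with white noise data, mixing was conjectured in \cite{KMV} and is the subject of the recent preprint \cite{KdV}, which also draws on the literature on Darboux transformations.

Section \ref{sec:flow} constructs the flow and shows that it is stable under very small perturbations. Sections \ref{sec:weights} and \ref{sec:limit} study the weights at the cut and the effect of adding a point. Section \ref{sec:position} locates the added soliton at time $t$, and Section \ref{sec:memory} shows that the points nearest to the cut do not matter. The last section proves Theorem \ref{thm:main}.

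\section{On the flow and its stability}
\label{sec:flow}

Let $\Omega$ be the set of Jacobi matrices with $a_n+|b_n|=O(|n|^{1/4})$. It has full measure, and by Carleman's criterion its elements are limit point at both ends. The \emph{open flow} on $[-N,N]$ is \eqref{eq:toda} with $a_{-N-1}=a_N=0$. It conserves the eigenvalues of the finite matrix, so its entries never exceed three times the largest initial entry in absolute value. Results like the next one are well known \cite{LLL,Agg}. We need the estimate in its proof.

\begin{lemma}
\label{lem:flow}
For $L\in\Omega$ there is exactly one solution $\Phi_tL$ of \eqref{eq:toda} whose entries are $O(|n|^{1/4})$ locally uniformly in $t$. The flow $\Phi_t$ preserves $\PP$.
\end{lemma}

\begin{proof}
Suppose that two trajectories agree initially on $[-N,N]$, satisfy \eqref{eq:toda} for $|n|<N$, and are bounded by $K$ on $[-N,N]$. Iterating the integral form of \eqref{eq:toda} bounds their difference at the sites $|n|\le N-i$ by
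\begin{equation}
\label{eq:cone}
2K(4K|t|)^i/i!.
\end{equation}
Taking $K=O(N^{1/4})$ and $i=\lfloor N/2\rfloor$ gives uniqueness, and shows that the open flows converge to a solution with the stated growth. The periodic flows converge to the same limit for the same reason. They preserve the product measure, because they conserve $\prod db_n\,da_n/a_n$, the energy, and $\prod a_n$.
\end{proof}

We now fix notation for the rest of the paper. By exchanging $f$ and $g$ we may assume that $x\ge0$, and we may take $D=x+|t|$ to be large. Fix $0<\delta<1/100$ and put
\[
R=\lceil D^\delta\rceil,\qquad \Lambda=\lceil\log D\rceil,\qquad w_0=2^{-\Lambda^2},\qquad N=\lceil D^2\rceil .
\]
A quantity is \emph{negligible} if it is $O(D^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Such statements are uniform in the sites and times involved and in the spectral parameter $\lambda\in[-\Lambda,\Lambda]$. We write $X\prec Y$ if $|X|\le R^CY$ for all large $D$, where $C$ is an absolute constant. Elsewhere $c$ and $C$ may depend on $\theta,f,g,\delta$.

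Clip each $a_n$ to $[D^{-A},D^A]$ and each $b_n$ to $[-D^A,D^A]$ before evaluating $f$ and $g$, and clip the values to $[-R,R]$. For $A$ large this changes $f$ and $g$ by $O(D^{-2})$ in $L^2$. After centering and dividing by $2R$ we may assume that $f$ and $g$ have mean zero, are bounded by $1$, and are $D^C$-Lipschitz functions of the clipped entries at the sites $|n|\le n_0$. Set $F(L)=f(S^x\Phi_tL)$. Since $\delta$ is arbitrary, it suffices to prove that
\begin{equation}
\label{eq:goal}
\E[gF]\prec D^{-1}.
\end{equation}

Call a matrix \emph{moderate} if $a_n+|b_n|\le(N+|n|)^{1/4}$ for all $n$.

\begin{proposition}
\label{prop:stable}
W.o.p.\ $L$ has the following property. If $L'$ is moderate and $|\log(a_n'/a_n)|+|b_n'-b_n|\le w_0^{1/4}$ for $|n|\le N$, then $F(L')-F(L)$ is negligible.
\end{proposition}

\begin{proof}
The matrix $L$ is moderate w.o.p. For moderate matrices, \eqref{eq:cone} on the scales $N,2N,4N,\dots$ lets us replace $\Phi_t$ by the open flow on $[-N,N]$ with negligible error. Relabel these sites $1,\dots,n$, and put $\eta=w_0^{1/4}$ and $\Delta=\sqrt\eta$. Minami's estimate holds for any fixed off-diagonal part \cite{CGK}. It says that an interval $I$ contains two eigenvalues with probability at most $C(n|I|)^2$. So w.o.p.\ all eigenvalue gaps exceed $2\Delta$. Interpolate linearly from $L$ to $L'$ in the coordinates $(\log a,b)$, and write $\partial$ for the derivative along the path. Then $\|\partial L\|\le CN\eta$, and the gaps stay above $\Delta$.

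Let $(\lambda,\psi)$ be a normalized eigenpair. We have $|\partial\lambda|\le\|\partial L\|$ and $\|\partial\psi\|\le\|\partial L\|/\Delta$. Choose $p$ with $\psi_p^2\ge1/n$, and recall that
\[
\psi_1=\psi_p\,a_1\cdots a_{p-1}/\det(\lambda-L_{[1,p-1]}).
\]
If $\varphi$ is supported in $[1,p-1]$ and $\xi=(L_{[1,p-1]}-\lambda)\varphi$, then $(L-\lambda)\varphi=\xi+c\delta_p$. Pairing with $\psi$ gives $|c|\le\sqrt n\|\xi\|$. So the component of $\varphi$ orthogonal to $\psi$ has norm at most $2\sqrt n\|\xi\|/\Delta$, and $\varphi_p=0$ then gives $\|\varphi\|\le4n\|\xi\|/\Delta$. This bounds the resolvent of $L_{[1,p-1]}$ at $\lambda$, and it follows that $|\partial\log\psi_1^2|\le N^C\eta/\Delta$.

By Moser's solution \cite{Moser}, the spectral weights at time $t$ are proportional to $w_i=(\psi^{(i)}_1)^2e^{-t\lambda_i}$. Give a set $I$ of indices the mass $\prod_{i\in I}w_i\prod_{i<i'\in I}(\lambda_i-\lambda_{i'})^2$, and let $\tau_p$ be the total mass of the sets of size $p$. By Heine's formulas $a_p(t)^2=\tau_{p-1}\tau_{p+1}/\tau_p^2$, and $b_1(t)+\dots+b_p(t)$ is the weighted average of $\sum_{i\in I}\lambda_i$ over these sets. Every mass has logarithmic derivative at most $N^C\eta/\Delta$. So the entries at time $t$ change by at most $N^C\sqrt\eta$.
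\end{proof}

\section{On the spectral weights of the restricted matrix}
\label{sec:weights}

Let $\nu_k$ be $a_k^2$ times the spectral measure at $\delta_{k+1}$ of the restriction $L_{>k}$ of $L$ to the sites $n>k$. It carries the same information as $(a_n,b_{n+1})_{n\ge k}$ and is independent of the other entries. Its law does not depend on $k$. We collect the known facts about it.

\begin{theorem}[\cite{ABG,DS,Maz,NTT,Spohn1}]
\label{thm:known}
Define
\[
\cE(z)=\int_0^\infty s^{\theta-1}e^{-s^2/2+isz}ds,\qquad \mu(\lambda)=\frac{\Gamma(\theta)}{\theta\sqrt{2\pi}}\,\frac{e^{-\lambda^2/2}}{|\cE(\lambda)|^2}.
\]
\begin{enumerate}[(i)]
\item The function $\mu$ is a probability density, and for $\im z\ge0$ we have
\[
|\cE(z)|=\Gamma(\theta)\exp\Big(-\theta\int\log|z-\xi|\,\mu(\xi)d\xi\Big).
\]
\item The density of states of $L$ is $\rho=\partial_\theta(\theta\mu)$.
\item We have $\nu_k=\sum w_i\delta_{\lambda_i}$, where the points $(\lambda_i,w_i)$ form a Poisson process of intensity $\m(d\lambda\,dw)=\theta\mu(\lambda)\,w^{-1}e^{-w}\,d\lambda\,dw$.
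\end{enumerate}
\end{theorem}

Part (iii) is the high temperature form of the independent Gamma weights. It is stated in \cite{NTT} for the normalized measure, which is a Dirichlet process, and multiplying by $a_k^2$ gives the version above. The functions $\mu$ and $\rho$ are even and of Schwartz class.

For a function $X$ of a Poisson process $\Pi$ of intensity $\m$, write $X_z=X(\Pi+\delta_z)$ and $\nabla_zX=X_z-X$. From \cite{LP} we use the Mecke formula $\E\sum_{z\in\Pi}H(z,\Pi)=\int\E H(z,\Pi+\delta_z)\,\m(dz)$ and the inequalities
\begin{equation}
\label{eq:poisson}
\Var X\le\int\E(\nabla_zX)^2\,d\m,\qquad \int(\E\nabla_{z_1}\cdots\nabla_{z_n}X)^2\,d\m^{\otimes n}\le n!\,\E X^2 .
\end{equation}
By the Mecke formula and Cauchy--Schwarz, if $0\le X\le1$ then
\begin{equation}
\label{eq:transfer}
\int_A\E X_z\,\m(dz)\le(1+\m(A))\,(\E X)^{1/2}.
\end{equation}
Thus negligible errors remain negligible when we add a point from a set of mass at most $D^C$.

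Now fix $\lambda\in\rr$. Let $\nu_n^-$ be the mirror image of $\nu_n$, built from $a_{n-1}^2$ and $L_{<n}$, and put
\[
r_n=\int\frac{\nu_n^-(d\xi)}{\lambda-\xi},\qquad h_n=\int\frac{\nu_n^-(d\xi)}{(\lambda-\xi)^2}.
\]
Theorem \ref{thm:known} gives, for $\eta>0$,
\begin{equation}
\label{eq:laplace}
\E e^{-\eta^2h_n}=\exp\Big(-\theta\int\log\Big(1+\frac{\eta^2}{(\lambda-\xi)^2}\Big)\mu(\xi)d\xi\Big)=\frac{|\cE(\lambda+i\eta)|^2}{|\cE(\lambda)|^2}.
\end{equation}
Since $\mu$ is bounded, $\PP(h_n>y)\le Cy^{-1/2}$ uniformly in $\lambda$. Also $r_n^2\le a_{n-1}^2h_n$. In particular $(\lambda-L_{<n})^{-1}\delta_{n-1}$ is almost surely in $\ell^2$. So there is a solution $u$ of $Lu=\lambda u$, unique up to a factor, which is square summable at $-\infty$ and vanishes nowhere. We call it the \emph{Weyl solution} and write
\[
\|\zeta\|_n^2=\sum_{i\le n}\zeta_i^2,\qquad s_n=\|u\|_n^2,\qquad J_n=\frac{a_nu_nu_{n+1}}{s_n}.
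\]
Then $r_n=a_{n-1}u_{n-1}/u_n$ and $h_n=s_{n-1}/u_n^2$. Hence $J_n=(\lambda-b_n-r_n)/(1+h_n)$, and $|J_n|\le|\lambda-b_n|+a_{n-1}$. Define
\[
\ell(\lambda)=\E\log(s_1/s_0)=\E\log(1+1/h_1),\qquad j(\lambda)=\E J_0 .
\]
The tail bound for $h_1$ shows that $\ell\ge c>0$.

In the same way we get a solution $u^+$ that is square summable at $+\infty$, with $s_n^+=\sum_{i>n}(u_i^+)^2$, $r_n^+=a_nu^+_{n+1}/u_n^+$ and $h_n^+=s_n^+/(u_n^+)^2$. Gluing $u$ and $u^+$ at $k$ gives the $\ell^2$ solution $G^k$ of $(L-\lambda)G^k=\delta_k$. It satisfies
\begin{equation}
\label{eq:green}
G^k_k=(b_k-\lambda+r_k+r_k^+)^{-1},\qquad \|G^k\|^2=(G_k^k)^2(1+h_k+h_k^+).
\end{equation}
As $b_k$ has a bounded density and is independent of $r_k+r_k^+$, we obtain $\PP(\|G^k\|>y)\le Cy^{-1/2}$.

Finally let $v^k$ be the \emph{Dirichlet solution}, defined by $v_n^k=0$ for $n\le k$ and $(L-\lambda)v^k=\delta_k$. Its entries to the right of $k$ are the orthonormal polynomials of $\nu_k$, and $v^k_n$ depends only on the sites in $[k,n-1]$. The sequence
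\[
u^k=v^k-G^k
\]
is a nonzero multiple of $u$. This identity is what lets us move the boundary.

\begin{lemma}
\label{lem:growth}
Let $X$ be any of $\log(u_n/u_0)^2$, $\log(s_n/s_0)$ and $\log(v^0_{n+1})^2$. For all $\lambda\in\rr$, $n\ge1$ and $y>0$,
\[
\PP(|X-n\ell(\lambda)|>y)\le C\exp\big(-c\min(y,y^2/n)\big).
\]
\end{lemma}

\begin{proof}
The product $a_0\cdots a_{n-1}u_n/u_0$ equals $\det(\lambda-L_{[0,n-1]})$ with $b_0$ replaced by $b_0+r_0$. It is affine in each of the independent variables $b_0+r_0,b_1,\dots,b_{n-1},a_0^2,\dots,a_{n-2}^2$. Each such variable $Z$ satisfies $\E|Z|^c\le C$ and $\sup_q\PP(|Z-q|\le\eps)\le C\eps^c$. For two variables $Z,Z'$ with these properties,
\[
\big|\log|Z-q|-\log|Z'-q|\big|\le\log\Big(1+\frac{|Z-Z'|}{\min(|Z-q|,|Z'-q|)}\Big)
\]
has an exponential tail, uniformly in $q$. So the Doob martingale of the logarithm of the determinant has increments with bounded conditional exponential moments. The $\log a_i$ also have exponential tails. Bernstein's inequality now gives the stated concentration of $\log(u_n/u_0)^2$ about its mean.

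The difference $\log s_n-\log u_n^2=\log(1+h_n)$ is stationary and has an exponential tail. This identifies the mean as $n\ell$ and gives the second case. For the third, replacing $b_0+r_0$ by $b_0$ is one more substitution of the kind above.
\end{proof}

\begin{proposition}
\label{prop:velocity}
We have $\rho=\theta\mu\ell$ and $j=-\mu'/\mu$. Moreover $\ell\le C\log(2+|\lambda|)$ and $j'\ell-j\ell'\ge c>0$. Consequently $\bar Y_\lambda=x\ell(\lambda)-tj(\lambda)$ satisfies
\begin{equation}
\label{eq:resonance}
\mu\{\lambda:|\bar Y_\lambda|\le y\}\le Cy/D\qquad\text{for all }y>0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Formula for $\ell$:} By Lemma \ref{lem:growth}, $\frac1n\E\log\det(\lambda-L_{[1,n]})^2\to\ell+\E\log a_0^2$. The mean empirical spectral measures converge to $\rho$, have bounded second moments, and have bounded densities by Wegner's estimate. This gives the Thouless formula
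\[
\ell(\lambda)=2\int\log|\lambda-\xi|\,\rho(\xi)d\xi-\Gamma'(\theta)/\Gamma(\theta).
\]
By Theorem \ref{thm:known}(i),
\begin{equation}
\label{eq:tba}
\log(\theta\mu(\lambda))=-\lambda^2/2+2\int\log|\lambda-\xi|\,\theta\mu(\xi)d\xi-\log(\sqrt{2\pi}\,\Gamma(\theta)).
\end{equation}
Differentiating in $\theta$ gives $\rho/(\theta\mu)=\ell$.

\emph{Formula for $j$:} Let $\omega(\eta)=|\cE|^2$ and $P(\eta)=\re(\cE'\overline{\cE})$, evaluated at $\lambda+i\eta$. From \eqref{eq:laplace} and the Mecke formula, $\E[r_0e^{-\eta^2h_0}]=-P(\eta)/\omega(0)$. Hence
\[
j=\E\frac{\lambda-r_0}{1+h_0}=\frac1{\omega(0)}\int_0^\infty2\eta e^{-\eta^2}(\lambda\omega+P)\,d\eta .
\]
The equation $\cE''+z\cE'+\theta\cE=0$ gives $\partial_\eta(\lambda\omega+2P)=2\eta P$. So the integrand is $-\partial_\eta[e^{-\eta^2}(\lambda\omega+2P)]$, and $j=\lambda+2P(0)/\omega(0)=-\mu'/\mu$. Differentiating \eqref{eq:tba} in $\lambda$ now gives
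\[
j(\lambda)=\lambda+2\int\log|\lambda-\xi|\,\theta\mu(\xi)j(\xi)d\xi .
\]

\emph{The Wronskian:} As $|\lambda|\to\infty$ these formulas give $j=\lambda+o(1)$, $j'\to1$, $\ell=2\log|\lambda|+O(1)$ and $\ell'=O(1/|\lambda|)$. So $j'\ell-j\ell'\to+\infty$, and it remains to exclude a zero $\lambda_0$. At such a point some combination $q=j-v_0\ell$ has a double zero. Put $p=\theta\mu q$ and
\[
U(z)=z+2\int\log(z-\xi)p(\xi)d\xi+\text{const},\qquad \im z\ge0,
\]
with the constant chosen so that $\re U=q$ on $\rr$ and $U(\lambda_0)=0$. On $\rr$ we have $\im U'=-2\pi p$, so $U'(\lambda_0)=0$ and $U''(\lambda_0)$ is real. The function $V=U/(z-\lambda_0)^2=V_1+iV_2$ is smooth up to the boundary, is real at $\lambda_0$, and satisfies $V=O(|z|^{-1})$ and $V'=O(|z|^{-2})$. Multiplying $\im U'=-2\pi p$ by $V_1/(\lambda-\lambda_0)^2$ and integrating gives
\[
-2\pi\theta\int\mu V_1^2\,d\lambda=\int\frac{\im V^2}{\lambda-\lambda_0}d\lambda+\int V_1V_2'\,d\lambda=\pi V(\lambda_0)^2+\iint_{\im z>0}|V'|^2 .
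\]
The last step uses Cauchy's and Green's formulas. The two sides have opposite signs, so $V=0$. This contradicts $q\sim\lambda$.

Finally, the angle $\vartheta=\arctan(j/\ell)$ has $\vartheta'\ge c/(1+\lambda^2)$, so its law under $\mu$ has a bounded density. Since $|\bar Y_\lambda|\ge cD|\sin(\vartheta-\vartheta_0)|$ for some $\vartheta_0=\vartheta_0(x,t)$, we get \eqref{eq:resonance}.
\end{proof}

We record a consequence of these estimates. If $|\lambda|\le\Lambda$ and $R/2\le n-k\le5R$, then w.o.p.
\begin{equation}
\label{eq:local}
\|u^k-v^k\|\le e^{\Lambda^{3/2}},\qquad e^{cR}\le\|v^k\|_n^2\le e^{R^{3/2}},\qquad s_{n+1}/s_n\le e^{\sqrt R}.
\end{equation}
In particular the unit vector $u1_{\le n}/\sqrt{s_n}$ can be computed w.o.p., up to its sign and a negligible error, from $v^{n-R}$.

\section{The half-line to whole-line limit}
\label{sec:limit}

Adding a point to $\nu_k$ does not commute with the flow, but it does so in the limit $k\to-\infty$. One formula covers both operations. Given $\alpha\ge0$ and a real sequence $\zeta$ for which $c_n=\alpha^2+\|\zeta\|_n^2$ is finite and positive, let $L[\zeta,\alpha]$ have the entries
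\begin{equation}
\label{eq:darboux}
a_n^*=a_n\frac{\sqrt{c_{n-1}c_{n+1}}}{c_n},\qquad b_n^*=b_n+\frac{a_n\zeta_n\zeta_{n+1}}{c_n}-\frac{a_{n-1}\zeta_{n-1}\zeta_n}{c_{n-1}} .
\end{equation}
We abbreviate $L[\zeta]=L[\zeta,1]$, and we put $T_\lambda L=L[u,0]$. The following algebraic facts are classical \cite{Uvarov,GT,Teschl}.
\begin{enumerate}[(D1)]
\item Adding $w\delta_\lambda$ to $\nu_k$ turns $L$ into $L[\sqrt w\,v^k]$. The squared entries of the new normalized half-line eigenvector are $c_{n-1}^{-1}-c_n^{-1}$.
\item If $L\zeta=\lambda'\zeta$, then $\psi_n=\zeta_n/\sqrt{c_{n-1}c_n}$ solves $L[\zeta,\alpha]\psi=\lambda'\psi$, and $\psi_n^2=c_{n-1}^{-1}-c_n^{-1}$.
\item If in addition $u$ is the Weyl solution at $\lambda$ and $\kappa_n=\sum_{i\le n}u_i\zeta_i$, then $u_n^*=(c_nu_n-\kappa_n\zeta_n)/\sqrt{c_{n-1}c_n}$ is the Weyl solution of $L[\zeta]$ at $\lambda$, and $s_n^*=s_n-\kappa_n^2/c_n$.
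\end{enumerate}

\begin{lemma}
\label{lem:cont}
Suppose that $L\zeta=\lambda\zeta$, and let $K_n=1+|\lambda|+\sum_{|i-n|\le2}(a_i+|b_i|)$. Then $a_n^*+|b_n^*|\le CK_n$. If $(\tilde\zeta,\tilde\alpha)$ is any other pair with
\[
|\tilde\alpha-\alpha|+\|\tilde\zeta-\zeta\|_{n+1}\le\eps\sqrt{c_{n-1}},\qquad\eps\le1/2,
\]
then using it in \eqref{eq:darboux} changes $\log a_n^*$ and $b_n^*$ by at most $C\eps K_n$.
\end{lemma}

\begin{proof}
The eigenvalue equation gives $|a_i\zeta_{i+1}|\le K_n\sqrt{c_i}$ for $i=n-1,n$. Since $(a_n^*)^2\le a_n^2+a_n^2\zeta_{n+1}^2/c_n$, the first claim follows. For the second, note also that $\tilde c_i/c_i=1+O(\eps)$ for $|i-n|\le1$.
\end{proof}

By the Lax form of \eqref{eq:toda}, every solution of $Lu=\lambda u$ extends to a solution of $L(t)u(t)=\lambda u(t)$ with $\dot u_n=\frac12(a_{n-1}u_{n-1}-a_nu_{n+1})$. Equivalently,
\begin{equation}
\label{eq:lax}
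\dot u_n=\tfrac12(\lambda-b_n)u_n-a_nu_{n+1},\qquad \dot u_{n+1}=a_nu_n-\tfrac12(\lambda-b_{n+1})u_{n+1}.
\end{equation}
The Wronskian of two such solutions is constant in $n$ and $t$. From now on $u$ and $u^+$ evolve in this way.

\begin{lemma}
\label{lem:commute}
Fix $\lambda$. Almost surely $u(t)$ is the Weyl solution of $L(t)$ for all $t$, and
\[
\dot s_n=-a_nu_nu_{n+1},\qquad \dot s_n^+=a_nu_n^+u_{n+1}^+,\qquad \Phi_t(L[u,\alpha])=L(t)[u(t),\alpha]\quad\text{for all }\alpha\ge0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:growth}, $u_n(0)$ decays exponentially as $n\to-\infty$. By \eqref{eq:lax}, $u_n^2+u_{n+1}^2$ changes by a factor of at most $\exp(O(|n|^{1/4}))$ in bounded time. So the decay persists, and $s_n$ may be differentiated term by term. The resulting sum telescopes. The same argument applies to $s_n^+$.

Now \eqref{eq:darboux} reads $b_n^*=b_n+\partial_t\log(c_{n-1}/c_n)$, which gives the first Toda equation for $(a^*,b^*)$. From \eqref{eq:lax} we get $\ddot c_n=a_n^2(u_{n+1}^2-u_n^2)$. Hence $c_n\ddot c_n-\dot c_n^2=a_n^2(c_{n-1}c_{n+1}-c_n^2)$, that is, $\partial_t^2\log c_n=(a_n^*)^2-a_n^2$. This gives the second equation. By Lemma \ref{lem:cont} the new solution lies in the uniqueness class of Lemma \ref{lem:flow}.
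\end{proof}

\begin{proposition}
\label{prop:mecke}
Let $\phi\ge0$ be continuous with compact support and let $H\ge0$ be measurable. With $c_n=1+\gamma s_n$,
\begin{equation}
\label{eq:mecke}
\E[\phi(L)_{nn}H(L)]=\int\theta\mu(\lambda)\phi(\lambda)\,\E\int_0^\infty\Big(\frac1{c_{n-1}}-\frac1{c_n}\Big)H(L[\sqrt\gamma\,u])\frac{d\gamma}\gamma\,d\lambda .
\end{equation}
Moreover $T_\lambda$ preserves $\PP$ for almost every $\lambda$.
\end{proposition}

\begin{proof}
First let $H$ be bounded, continuous and local. Expand $\phi(L_{>k})_{nn}$ in eigenvectors. By the Mecke formula and (D1),
\[
\E[\phi(L_{>k})_{nn}H(L)]=\int\phi(\lambda)\,\E\Big[\Big(\frac1{1+w\|v^k\|_{n-1}^2}-\frac1{1+w\|v^k\|_n^2}\Big)H(L[\sqrt w\,v^k])\Big]d\m .
\]
Substitute $w=\gamma/\|u^k\|_n^2$ and let $k\to-\infty$. The norms $\|G^k\|$ are tight and $\|u^k\|_n\to\infty$ in probability. So $w\to0$ and $\|\sqrt w\,v^k-\sqrt w\,u^k\|\to0$ in probability, while $\sqrt w\,u^k=\pm\sqrt\gamma\,u/\sqrt{s_n}$. On the left, $\phi(L_{>k})_{nn}\to\phi(L)_{nn}$ by strong resolvent convergence. Fatou's lemma gives \eqref{eq:mecke} with $\ge$ in place of equality. For $H=1$ the two sides are $\int\phi\rho$ and $\int\phi\,\theta\mu\ell$, which are equal. Two ordered measures of equal mass coincide, so \eqref{eq:mecke} holds.

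Now let $n\to-\infty$ in \eqref{eq:mecke}, with $H$ as before. By mixing of the shift the left side tends to $\E H\int\phi\rho$. On the right the weight is concentrated where $\gamma s_n$ is of order one. There $L[\sqrt\gamma\,u]\to T_\lambda L$ at every fixed site, by Lemma \ref{lem:cont}. The total weight is $\log(s_n/s_{n-1})$, so by mixing the limit is $\int\phi\rho\,\E H(T_\lambda L)\,d\lambda$. Let $\phi$ vary, and let $H$ run through a countable determining family.
\end{proof}

\section{Distribution of the soliton position}
\label{sec:position}

The soliton in $L[\sqrt\gamma\,u]$ sits where $\gamma s_n(t)$ is of order one. Whether a soliton started at the origin is to the left of $x$ at time $t$ is therefore decided by the sign of
\[
Y_\lambda=\log\frac{s_x(t)}{s_0(0)}=\log\frac{s_x(0)}{s_0(0)}-\int_0^tJ_x(\tau)d\tau .
\]
We show that $Y_\lambda$ fluctuates on the scale $\sqrt D$, and that it is spread out on this scale. Throughout the section $|\lambda|\le\Lambda$.

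\begin{proposition}
\label{prop:conc}
W.o.p.\ $|Y_\lambda-\bar Y_\lambda|\le R\sqrt D$.
\end{proposition}

\begin{proof}
In terms of $e=u/\sqrt{s_n}$ we have $J_n=(\lambda-b_n)e_n^2-a_{n-1}e_{n-1}e_n$. By \eqref{eq:local}, using $v^{n-R}$ in place of $u$ changes this negligibly in every $L^p$, and it produces a function of the sites in $[n-R,n]$. Let $M=\lceil D\rceil$. Splitting the sum into $R+1$ sums of independent terms gives $\|\sum_{n=1}^M(J_n-j)\|_{L^p}\le C_p\Lambda\sqrt{DR}$. Now write
\[
Y_\lambda=\frac1M\sum_{n=1}^M\Big(\log\frac{s_n(0)}{s_0(0)}-\int_0^tJ_n(\tau)d\tau+\log\frac{s_x(t)}{s_n(t)}\Big).
\]
Invariance of $\PP$ and Lemma \ref{lem:growth} give $\|Y_\lambda-\bar Y_\lambda\|_{L^p}\le C_p\Lambda\sqrt{DR}$ for every $p$. Markov's inequality finishes the proof.
\end{proof}

\begin{proposition}
\label{prop:anti}
We have $\sup_y\PP(|Y_\lambda-y|\le1)\prec D^{-1/2}$. Consequently
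\begin{equation}
\label{eq:both}
\int_{-\Lambda}^\Lambda\PP(|Y_\lambda|\le2R^2)\,\mu(\lambda)d\lambda\prec D^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
We insert a second soliton which crosses between $(0,0)$ and $(x,t)$. This barely changes the law of $L$, yet it pushes $Y_\lambda$ in a fixed direction.

\emph{The insertion:} The function $j/\ell$ is odd and strictly increasing. So on one of the intervals $I=\pm[1,2]$ we have $\bar Y_{\lambda'}\ge cD$. Choose an integer $M\ge cD$ such that $3M\ell(\lambda')\le\bar Y_{\lambda'}$ on $I$. Fix a smooth $\phi\ge0$ supported in $I$ for which $\pi=\phi\rho$ is a probability density. Sample $\lambda'$ from $\pi$, independently of $L$, and let primes denote quantities at $\lambda'$. Then sample $\gamma$ from
\[
\frac1{\log(s'_{2M}/s'_M)}\Big(\frac1{1+\gamma s'_M}-\frac1{1+\gamma s'_{2M}}\Big)\frac{d\gamma}\gamma ,
\]
and put $\zeta=\sqrt\gamma\,u'$ and $L^*=L[\zeta]$. Summing \eqref{eq:mecke} over $M<n\le2M$ gives
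\[
\E\Big[\frac{\log(s'_{2M}/s'_M)}{M\ell(\lambda')}H(L^*)\Big]=\E\Big[\frac QMH(L)\Big],\qquad Q=\sum_{M<n\le2M}\phi(L)_{nn}.
\]
The weight on the left is $1+O(D^{-1/2})$ in $L^1$ by Lemma \ref{lem:growth}. The same is true of $Q/M$. Indeed $Q$ has mean $M$ and is $\sqrt M\|\phi'\|_\infty$-Lipschitz in the Hilbert--Schmidt norm, and the laws of $a_n$ and $b_n$ satisfy Poincar\'e inequalities. So the law of $L^*$ is within $CD^{-1/2}$ of $\PP$ in total variation.

\emph{The effect on $Y_\lambda$:} Apply (D3) at every time. We have $\dot\kappa_n=-\frac12a_n(u_n\zeta_{n+1}+u_{n+1}\zeta_n)$, and this gives $\dot s_n^*=-a_n^*u_n^*u_{n+1}^*$. Therefore
\[
Y_\lambda(L^*)-Y_\lambda(L)=\log\Big(1-\frac{\kappa_x^2}{s_xc_x}\Big)(t)-\log\Big(1-\frac{\kappa_0^2}{s_0c_0}\Big)(0).
\]
W.o.p.\ $e^{-R}/s'_{2M}\le\gamma\le e^R/s'_M$. By Lemma \ref{lem:growth} and Proposition \ref{prop:conc}, w.o.p.\ we then have $\gamma s_0'(0)\le e^{-cD}$ and $\gamma s_x'(t)\ge e^{cD}$. Since $\kappa_0^2\le\gamma s_0s_0'$, the second logarithm is negligible. The first is never positive.

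Call a site $n$ \emph{good} if at time $t$ we have $h_n\le1/9$ and $\pi\{\lambda':h_n'\le1/9\}\ge1/2$. Suppose that $h_x$ and $h_x'$ are both at most $1/9$. Then the unit vectors along $u1_{\le x}$ and $u'1_{\le x}$ each carry at least $9/10$ of their mass at $x$. Their inner product is at least $4/5$ in absolute value, so the first logarithm is at most $-\log2$. Let $\chi$ clip a real number to $[y-2,y+2]$. Up to a negligible term we have shown that
\begin{equation}
\label{eq:goodsite}
c\,\PP(|Y_\lambda-y|\le1,\ x\text{ good})\le\E[\chi(Y_\lambda(L))-\chi(Y_\lambda(L^*))]\le CD^{-1/2}.
\end{equation}

\emph{Finding a good site:} The variable $h_n/a_{n-1}^2$ is independent of $a_{n-1}$ and is tight uniformly in $\lambda$, and $a_{n-1}$ can be arbitrarily small. So with probability at least $c$ a site is good even with the constants $(1/11,4/5)$ in place of $(1/9,1/2)$. Consider the same event with the constants $(1/10,3/4)$ and with $v^{n-R}$ in place of the Weyl solutions. By \eqref{eq:local} and Fubini, it has probability at least $c/2$, and w.o.p.\ it implies that $n$ is good. These events are independent for sites more than $R$ apart. So w.o.p.\ some $x'\in[x,x+2R^2]$ is good. W.o.p.\ moving $x$ to any such $x'$ changes $Y_\lambda$ by less than $R^3$. The bound \eqref{eq:goodsite} holds equally at each $x'$, so summing it over $x'$ and over $O(R^3)$ values of $y$ proves the first claim.

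By Proposition \ref{prop:conc}, only the $\lambda$ with $|\bar Y_\lambda|\le2R\sqrt D$ contribute to \eqref{eq:both}, up to a negligible error. By \eqref{eq:resonance} they have measure $\prec D^{-1/2}$.
\end{proof}

From now on the boundary is at $k=-4R$, and $\Pi$ is the Poisson process of $\nu_k$. For a point $z=(\lambda,w)$ we write $y=\log(1/w)$, and we put $y_0=\log(1/w_0)$. Define
\[
A=\{|\lambda|\le\Lambda,\ y_0<y\le D^2\},\qquad \Theta_\lambda=1\{Y_\lambda>0\}\,(F\circ T_\lambda-F).
\]

\begin{proposition}
\label{prop:response}
The integral
\[
\int_A\E\Big[|F_z-F|\,1\{Y_\lambda\le y-R^2\}+|F_z-F\circ T_\lambda|\,1\{Y_\lambda\ge y+R^2\}\Big]\m(dz)
\]
is negligible. For almost every $\lambda$ we have $|\E\Theta_\lambda|\le\PP(|Y_\lambda|\le R)$, up to a negligible term.
\end{proposition}

\begin{proof}
By (D1), $F_z=F(L[\sqrt w\,v^k])$. By \eqref{eq:transfer}, the matrix $L[\sqrt w\,v^k]$ has the property in Proposition \ref{prop:stable} outside a set of negligible $\m|_A\otimes\PP$ measure. W.o.p.\ $\sqrt w\,\|u^k-v^k\|\le w_0^{1/3}$. Lemma \ref{lem:cont} then shows that w.o.p.\ $L[\sqrt w\,u^k]$ is moderate and is close enough to serve as $L'$. So by Lemma \ref{lem:commute} we may replace $F_z$ by $f(S^xL(t)[\sqrt w\,u^k(t)])$. For $|n-x|\le n_0+1$, \eqref{eq:local} gives w.o.p.
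\[
\log\big(w\|u^k(t)\|_n^2\big)=Y_\lambda-y+O(R^{3/2}).
\]
By Lemma \ref{lem:cont} we may replace $\sqrt w\,u^k(t)$ by $0$ when $Y_\lambda\le y-R^2$, and we may replace $\alpha=1$ by $\alpha=0$ when $Y_\lambda\ge y+R^2$. Since $T_\lambda$ commutes with $\Phi_t$, this proves the first claim.

For the second, let $Y_\lambda^+=\log(s_x^+(t)/s_0^+(0))$. By (D2), the solution $\psi_n=u_n/\sqrt{s_{n-1}s_n}$ for $T_\lambda L$ has $\sum_{i>n}\psi_i^2=1/s_n$, and $a_n^*\psi_n\psi_{n+1}=\partial_t(1/s_n)$. Therefore $Y_\lambda^+(T_\lambda L)=-Y_\lambda(L)$. As $T_\lambda$ preserves $\PP$,
\[
\E\Theta_\lambda=\E\big[(1\{Y_\lambda^+<0\}-1\{Y_\lambda>0\})F\big].
\]
The two indicators differ only if $|Y_\lambda|\le|Y_\lambda+Y_\lambda^+|$. Let $W$ be the constant Wronskian of $u$ and $u^+$. Then $s_ns_n^+/W^2=(1+h_n)h_n^+(G_n^n)^2$. The logarithm of this lies in $[-R/2,R/2]$ w.o.p., by \eqref{eq:green}, the tail bounds of Section \ref{sec:weights}, and the inequality $h_n^+\ge(u^+_{n+1}/u^+_n)^2$ combined with the mirror image of Lemma \ref{lem:growth}. So $|Y_\lambda+Y_\lambda^+|\le R$ w.o.p.
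\end{proof}

\section{Loss of memory of the boundary}
\label{sec:memory}

Proposition \ref{prop:response} says nothing about the heavy points, with $w\ge w_0$, so we will condition on them. They are essentially determined by the first $R$ rows after the cut, and those rows are independent of $g$. To make this precise, define
\[
B=\{|\lambda|\le\Lambda,\ w_0\le w\le\Lambda^2\},\qquad \Sigma=\{|\lambda|\le\Lambda,\ y_0<y\le R^2\}.
\]
Divide $B$ into squares of side $\eps=w_0^2$ in the coordinates $(\lambda,w)$. Let $\hat\Pi$ record the number of points in each square, and set $\hat g=\E[g\,|\,\hat\Pi,\Pi_\Sigma]$.

\begin{lemma}
\label{lem:ghat}
The quantity $\E(g-\hat g)^2$ is negligible.
\end{lemma}

\begin{proof}
\emph{Points outside $B\cup\Sigma$:} Lemma \ref{lem:cont} with $\zeta=0$ gives $|\nabla_zg|\le\min(2,X\sqrt w)$, where $X=D^C\|v^k\|_{n_0+1}\max_{|n|\le n_0}K_n$. The recursion for $v^k$ shows that $\|\log(1+X)\|_{L^p}\le C_pR\log(2+|\lambda|)$ for every $p$. Moreover
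\[
\int_{y_1}^\infty\min(2,Xe^{-y/2})^2dy\le C\log(1+X^2e^{-y_1}).
\]
Take $y_1=R^2$ for $|\lambda|\le\Lambda$. For $|\lambda|>\Lambda$ take $y_1=0$ and use the Gaussian tail of $\mu$. What remains of the complement of $B\cup\Sigma$ has negligible mass. By the first inequality in \eqref{eq:poisson}, applied conditionally, $g-\E[g\,|\,\Pi_{B\cup\Sigma}]$ is negligible in $L^2$.

\emph{Rounding in $B$:} Given $\hat\Pi$, the points of $B$ are independent. By the Efron--Stein inequality and the Mecke formula, the remaining squared error is at most $\int_B\E|g_z-g_{z'}|\,\m(dz)$, where $z'$ is sampled from $\m$ in the square containing $z$. By \eqref{eq:darboux}, the entries $(a_n^*)^2$ and $b_n^*$ with $|n|\le n_0$ are rational functions of $(\lambda,w)$ of degree $O(R)$. So they have $O(R)$ intervals of monotonicity on any horizontal or vertical line, and $g_z$ has variation at most $D^C$ on such a line. The density of $\m$ is at most $C/w_0$ on $B$ and varies by a bounded factor on each square. The $L^1$ Poincar\'e inequality on the squares now bounds the integral by $D^C\eps/w_0$.
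\end{proof}

\begin{lemma}
\label{lem:heavy}
W.o.p.\ $\hat\Pi$ coincides with a function of the entries at the sites in $[-4R,-3R]$.
\end{lemma}

\begin{proof}
These entries determine a measure $\tilde\nu$, the Gauss quadrature with $R$ nodes, whose moments up to order $2R-1$ are those of $\nu_k$. By the Chebyshev--Markov--Stieltjes inequalities \cite{Akh}, the two distribution functions differ at $\lambda$ by at most $\|v^k\|_{k+R}^{-2}$. By Lemma \ref{lem:growth} this is at most $e^{-cR}$, except with probability $Ce^{-cR}$. Take a union bound over $\lambda\in\eps\zz\cap[-\Lambda,\Lambda]$. We find that w.o.p.\ $\tilde\nu$ and $\nu_k$ agree to within $\eps^2$ on every interval of this grid.

First moment bounds for $\Pi$ show that the following also hold w.o.p. No grid interval contains two atoms of weight above $\eps^3$. The lighter atoms have total weight at most $\eps^2$. No weight exceeds $\Lambda^2$, and no weight above $w_0/2$ lies within $2\eps^2$ of $\eps\zz$. On these events $\hat\Pi$ is found by rounding the $\tilde\nu$-masses of the grid intervals.
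\end{proof}

\begin{proposition}
\label{prop:memory}
The variable $\E[g\,|\,\hat\Pi]$ is negligible in $L^1$. For almost every $|\lambda|\le\Lambda$ there is a deterministic number $g_1(\lambda)$, with $|g_1(\lambda)|\le R^2$, such that
\[
\int_{y_0}^{R^2}\E[\nabla_zg\,|\,\hat\Pi]\,dy-g_1(\lambda)
\]
is negligible in $L^1$.
\end{proposition}

\begin{proof}
We test against an arbitrary function $H$ of $\hat\Pi$ with $|H|\le1$. By Lemma \ref{lem:heavy} we may replace $H$ by a function of the sites $n\le-3R$. Such a function is independent of $g$, and $\E g=0$. This proves the first claim.

In the rest of the proof each replacement is justified by \eqref{eq:local} and Lemma \ref{lem:cont}, and has a negligible error w.o.p. Let $\sigma=\log\|u^k\|_{-R}^2$, so that w.o.p.\ $y_0<\sigma<R^2/2$. First replace $g_z$ by $g(L[e^{-y/2}u^k])$. For $y<\sigma$ this may be replaced by $g(T_\lambda L)$, and for $y>\sigma+R^2/2$ by $g(L)$. So $\int_{y_0}^{R^2}\nabla_zg\,dy$ becomes
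\[
(\sigma-y_0)\,(g\circ T_\lambda-g)+\int_0^{R^2/2}\Big(g\big(L[e^{-y/2}u/\sqrt{s_{-R}}\,]\big)-g(L)\Big)dy .
\]
In the first term, compute $\sigma$ from $v^k$ and clip it to $[y_0,R^2]$. It then depends only on the sites $n<-R$. Compute $g\circ T_\lambda$ from $v^{-R}$, so that it depends only on the sites $n\ge-R$. The second factor is now independent of the pair $(H,\sigma)$, and its mean is negligible because $T_\lambda$ preserves $\PP$. So the first term contributes negligibly.

In the second term use $v^{-2R}/\|v^{-2R}\|_{-R}$ in place of $u/\sqrt{s_{-R}}$. The result depends only on the sites $n\ge-2R$, so it is independent of $H$. We let $g_1(\lambda)$ be its mean.
\end{proof}

\section{Decay of the correlations}

We will use the Clark--Ocone covariance identity \cite{LP}. For bounded functions $X,X'$ of a Poisson process on $\Sigma$ it reads
\[
\Cov(X,X')=\int_\Sigma\E\big[\E[\nabla_zX\,|\,\mathcal F_z]\,\nabla_zX'\big]\m(dz),
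\]
where $\mathcal F_z$ is generated by the points whose $y$ coordinate is smaller than that of $z$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove \eqref{eq:goal}. By Lemma \ref{lem:ghat} we may replace $g$ by $\hat g$. Let $\cH$ be generated by the points of $\Pi$ outside $\Sigma$ and by the entries of $L$ that are not encoded in $\nu_k$. Conditionally on $\cH$, apply the covariance identity to $\hat g$ and $F$, and then apply it once more to the two factors in the integrand. This gives
\begin{equation}
\label{eq:chaos}
\begin{split}
\E[\hat gF]={}&\E\big[\E[g\,|\,\hat\Pi]\,F\big]+\int_\Sigma\E\big[\E[\nabla_zg\,|\,\hat\Pi]\,\nabla_zF\big]\m(dz)\\
&+\int_{\Sigma^2}\E\big[X(z,z')\,\nabla_z\nabla_{z'}F\big]\m(dz)\m(dz').
\end{split}
\end{equation}
Here $X(z,z')$ is a function of $\Pi_{B\cup\Sigma}$, and $|X|\le4$. The first term is negligible by Proposition \ref{prop:memory}. Negligible errors are omitted below.

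\emph{The first order term:} By Proposition \ref{prop:response}, for $z\in\Sigma$ we may replace $\nabla_zF$ by $\Theta_\lambda$ unless $|Y_\lambda|\le2R^2$. By \eqref{eq:both} the exceptional event contributes $\prec D^{-1}$. Now $\Theta_\lambda$ does not depend on $y$, and $1-e^{-w}$ is negligible on $\Sigma$. So we can integrate over $y$ using Proposition \ref{prop:memory}. We are left with
\[
\int_{-\Lambda}^\Lambda g_1(\lambda)\,\E\Theta_\lambda\;\theta\mu(\lambda)d\lambda ,
\]
which is $\prec D^{-1}$ by Proposition \ref{prop:response} and \eqref{eq:both}.

\emph{The second order term:} Split $[-\Lambda,\Lambda]$ into the set $Z_0=\{|\bar Y_\lambda|\le4R\sqrt D\}$ and the sets $Z_\pm=\{\pm\bar Y_\lambda>4R\sqrt D\}$. By \eqref{eq:resonance},
\begin{equation}
\label{eq:Z}
\mu(Z_0)\prec D^{-1/2},\qquad \int_{Z_+}\frac{\mu(\lambda)}{\bar Y_\lambda}d\lambda\prec D^{-1}.
\end{equation}
By Propositions \ref{prop:conc} and \ref{prop:response}, we may replace $F_z$ by $F$ if $\lambda\in Z_-$. We may replace it by $F\circ T_\lambda$ if $\lambda\in Z_+$ and $y_0<y\le\bar Y_\lambda/2$. By \eqref{eq:transfer}, both replacements remain valid when a second point from $A$ has already been added. So the terms with $\lambda$ or $\lambda'$ in $Z_-$ drop out. Also, inside $\nabla_z\nabla_{z'}F$, a point with $\lambda\in Z_+$ may be averaged over the points with the same $\lambda$ in
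\[
\cM=\{\lambda\in Z_+,\ \bar Y_\lambda/4\le y\le\bar Y_\lambda/2\}.
\]
This region is contained in $A$ and is disjoint from $B\cup\Sigma$. Let $\cH'$ be generated by everything except the points in $\cM$, so that $X(z,z')$ is $\cH'$-measurable. There are three cases.

If $\lambda,\lambda'\in Z_+$, we move both points. The contribution becomes
\[
\E\int_{\cM^2}\tilde X(z,z')\,\E[\nabla_z\nabla_{z'}F\,|\,\cH']\,\m(dz)\m(dz'),\qquad |\tilde X(z,z')|\le\frac{CR^4}{\bar Y_\lambda\bar Y_{\lambda'}}.
\]
By Cauchy--Schwarz and the second inequality in \eqref{eq:poisson} with $n=2$, this is at most $CR^4\int_\cM\bar Y_\lambda^{-2}d\m$ in absolute value. That is $\prec D^{-1}$ by \eqref{eq:Z}.

If $\lambda\in Z_+$ and $\lambda'\in Z_0$, we move only $z$ and apply \eqref{eq:poisson} with $n=1$ to $\nabla_{z'}F$. The resulting bound is $CR^4\mu(Z_0)(\int_\cM\bar Y_\lambda^{-2}d\m)^{1/2}\prec D^{-1}$. The same holds with the roles of the two points exchanged.

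If $\lambda,\lambda'\in Z_0$, the trivial bound $CR^4\mu(Z_0)^2\prec D^{-1}$ is enough.

All three terms of \eqref{eq:chaos} are therefore $\prec D^{-1}$, which proves \eqref{eq:goal} and the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agg} A.~Aggarwal, \emph{Asymptotic scattering relation for the Toda lattice}, arXiv:2503.08018.

\bibitem{AN} A.~Aggarwal and M.~Nicoletti, \emph{Fluctuations for the Toda lattice}, arXiv:2604.14346.

\bibitem{Akh} N.~I. Akhiezer, \emph{The classical moment problem and some related questions in analysis}, Hafner, 1965.

\bibitem{ABG} R.~Allez, J.-P. Bouchaud, and A.~Guionnet, \emph{Invariant beta ensembles and the Gauss--Wigner crossover}, Phys. Rev. Lett. \textbf{109} (2012).

\bibitem{CGK} J.-M. Combes, F.~Germinet, and A.~Klein, \emph{Generalized eigenvalue-counting estimates for the Anderson model}, J. Stat. Phys. \textbf{135} (2009).

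\bibitem{Doyon} B.~Doyon, \emph{Exact large-scale correlations in integrable systems out of equilibrium}, SciPost Phys. \textbf{5} (2018).

\bibitem{DE} I.~Dumitriu and A.~Edelman, \emph{Matrix models for beta ensembles}, J. Math. Phys. \textbf{43} (2002).

\bibitem{DS} T.~K. Duy and T.~Shirai, \emph{The mean spectral measures of random Jacobi matrices related to Gaussian beta ensembles}, Electron. Commun. Probab. \textbf{20} (2015).

\bibitem{GT} F.~Gesztesy and G.~Teschl, \emph{Commutation methods for Jacobi operators}, J. Differential Equations \textbf{128} (1996).

\bibitem{GH} A.~Gonzalez and D.~Holcomb, \emph{Evolution of the stochastic Airy eigenvalues under a changing boundary}, arXiv:2002.12191.

\bibitem{KMV} R.~Killip, J.~Murphy, and M.~Visan, \emph{Invariance of white noise for KdV on the line}, Invent. Math. \textbf{222} (2020).

\bibitem{LLL} O.~E. Lanford, J.~L. Lebowitz, and E.~H. Lieb, \emph{Time evolution of infinite anharmonic systems}, J. Stat. Phys. \textbf{16} (1977).

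\bibitem{LP} G.~Last and M.~Penrose, \emph{Poisson process Fock space representation, chaos expansion and covariance inequalities}, Probab. Theory Related Fields \textbf{150} (2011).

\bibitem{LPS} J.~L. Lebowitz, J.~K. Percus, and J.~Sykes, \emph{Time evolution of the total distribution function of a one-dimensional system of hard rods}, Phys. Rev. \textbf{171} (1968).

\bibitem{Maz} G.~Mazzuca, \emph{On the mean density of states of some matrices related to the beta ensembles and an application to the Toda lattice}, J. Math. Phys. \textbf{63} (2022).

\bibitem{MGK} G.~Mazzuca, T.~Grava, T.~Kriecherbauer, K.~McLaughlin, C.~Mendl, and H.~Spohn, \emph{Equilibrium spacetime correlations of the Toda lattice on the hydrodynamic scale}, J. Stat. Phys. \textbf{190} (2023).

\bibitem{KdV} \emph{Mixing of the white noise KdV flow on the line}, preprint, arXiv:2612.17147.

\bibitem{Moser} J.~Moser, \emph{Finitely many mass points on the line under the influence of an exponential potential -- an integrable system}, Lecture Notes in Phys. \textbf{38}, Springer, 1975.

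\bibitem{NTT} F.~Nakano, H.~D. Trinh, and K.~D. Trinh, \emph{The spectral measures of random Jacobi matrices related to beta ensembles at high temperature and Dirichlet processes}, arXiv:2601.13674.

\bibitem{Sinai} Ya.~G. Sinai, \emph{Ergodic properties of a gas of one-dimensional hard rods with an infinite number of degrees of freedom}, Funct. Anal. Appl. \textbf{6} (1972).

\bibitem{Spohn1} H.~Spohn, \emph{Generalized Gibbs ensembles of the classical Toda chain}, J. Stat. Phys. \textbf{180} (2020).

\bibitem{Spohn2} H.~Spohn, \emph{Ballistic space-time correlators of the classical Toda lattice}, J. Phys. A \textbf{53} (2020).

\bibitem{Teschl} G.~Teschl, \emph{Jacobi operators and completely integrable nonlinear lattices}, Amer. Math. Soc., 2000.

\bibitem{Uvarov} V.~B. Uvarov, \emph{The connection between systems of polynomials orthogonal with respect to different distribution functions}, USSR Comput. Math. Math. Phys. \textbf{9} (1969).

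\end{thebibliography}

\end{document}
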